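\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\Z{{\mathbb Z}}
\def\N{{\mathbb N}}
\def\Q{{\mathbb Q}}
\def\T{{\mathbb T}}
\def\EE{{\mathbb E}}
\def\cA{{\mathcal A}}
\def\cD{{\mathcal D}}
\def\cF{{\mathcal F}}
\def\cS{{\mathcal S}}
\def\eps{\varepsilon}
\def\wt{\widetilde}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\norm}[1]{\left\|#1\right\|}

\begin{document}

\title[The Bethe--Sommerfeld property for prescribed frequencies]{\sc On the Bethe--Sommerfeld property for quasi-periodic potentials with prescribed frequencies}
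\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Given any $\nu\ge2$ rationally independent frequencies and any $d\geq 1$, we construct arbitrarily small quasi-periodic potentials on $\R^d$, with these frequencies along each axis, whose Schr\"odinger operators have purely singular continuous spectrum of Hausdorff dimension zero. Thus the Bethe--Sommerfeld property fails in every dimension, even for Diophantine frequencies. For almost every choice of the frequencies, the sampling function can be of class $C^r$ for any $r<(\nu-1)/2$. The main tool is a concentration inequality for finite-gap potentials with random phases.
\end{abstract}

\maketitle

\section{Introduction}

A Schr\"odinger operator $H_V=-\Delta+V$ on $L^2(\R^d)$ is said to have the \emph{Bethe--Sommerfeld property} if its spectrum contains a half-line. Bethe and Sommerfeld predicted this property for periodic potentials. After work of Skriganov, Veliev and others, it was proved for all smooth periodic potentials and all $d\ge2$ by Parnovski \cite{Pa}.

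The quasi-periodic case is much harder, because of small divisors. Karpeshina and Shterenberg \cite{KS} proved the property for a class of trigonometric polynomials on $\R^2$ with the basic frequencies
\begin{equation}\label{eq: KS}
(1,0),\quad(\alpha,0),\quad(0,1),\quad(0,\alpha),
\end{equation}
where $\alpha$ is Diophantine. Karpeshina, Parnovski and Shterenberg \cite{KPS} proved it in every dimension $d\ge 2$, for trigonometric polynomials with given coefficients and almost every choice of the basic frequencies. In the other direction, Damanik, Fillman and Gorodetski \cite{DFG19} found limit-periodic potentials without the property. Their construction passes through periodic potentials with longer and longer periods, so the frequency module of the limit is not finitely generated.

A related problem arises already on the line. Damanik, Fillman and Lukic \cite{DFL} constructed limit-periodic potentials on $\R$ whose spectrum is a Cantor set of measure zero, and asked whether there are quasi-periodic ones. Doubts about the existence of smooth examples were expressed in \cite{DFG14}. Indeed, for Diophantine frequencies and an analytic sampling function, the spectrum has positive measure by the theorem of Dinaburg and Sinai \cite{DS}.

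In this paper we consider both problems for frequencies which are given in advance. Let us fix the setting. We write $\T=\R/\Z$, and call $\omega\in\R^\nu$ a \emph{frequency vector} if $\nu\ge2$ and the coordinates of $\omega$ are linearly independent over $\Q$. A continuous \emph{sampling function} $F:\T^\nu\to\R$ and a \emph{phase} $\theta=(\theta_1,\dots,\theta_d)\in(\T^\nu)^d$ define the potential
\begin{equation}\label{eq: potential}
V_{F,\theta}(x)=F(\theta_1+x_1\omega)+\dots+F(\theta_d+x_d\omega),\qquad x\in\R^d.
\end{equation}
It is quasi-periodic, with $d\nu$ basic frequencies. For $d=1$ this is the general quasi-periodic potential with frequency vector $\omega$. For $d=2$ and $2\pi\omega=(1,\alpha)$, the basic frequencies are those in \eqref{eq: KS}.

\begin{definition}[Thin sets]
A closed set $\Sigma\subset\R$ is called \emph{thin} if every bounded subset of $\Sigma$ has lower box-counting dimension zero.
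\end{definition}

A thin set has Hausdorff dimension zero. In particular, it has Lebesgue measure zero and contains no interval.

\subsection{Qualitative results: Every frequency and every dimension}

Our first result answers the question of \cite{DFL} for every frequency vector. It also shows that no arithmetic condition on $\omega$ implies the Bethe--Sommerfeld property for the potentials \eqref{eq: potential}.

\begin{theorem}\label{thm: main}
For every frequency vector $\omega\in\R^\nu$ there is a sampling function $F$, of arbitrarily small supremum norm, such that for every $d\ge1$ and every $\theta\in(\T^\nu)^d$ the potential $V=V_{F,\theta}$ satisfies the following.
\begin{enumerate}
\item $V\in C^\infty(\R^d)$, and all its derivatives are bounded.
\item The spectrum of $H_V$ is thin.
\item The spectrum of $H_V$ is purely singular continuous.
\end{enumerate}
\end{theorem}

By (3), the spectrum has no isolated points, so it is an unbounded Cantor set.

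On the lattice $\Z^d$, Helffer, Liu, Qu and Zhou \cite{HLQZ} recently obtained quasi-periodic operators with Cantor spectrum from the critical almost Mathieu operator, for a dense set of frequencies. The critical operator requires one particular value of the coupling constant, whereas on $\R^d$ high energy corresponds to weak coupling. Spectra of measure zero are also known for potentials generated by subshifts \cite{DFG14} and by discontinuous sampling functions \cite{CDFG}. These potentials are not almost periodic in the sense of Bohr.

\subsection{Quantitative results: Smoothness of the sampling function}

By \cite{DS}, the function $F$ in Theorem \ref{thm: main} cannot be analytic when $\omega$ is Diophantine. The smoothness which we obtain depends on $\omega$ through the following classical exponent.

\begin{definition}[Uniform exponent]
For a frequency vector $\omega$, let $\hat\lambda(\omega)$ be the supremum of the numbers $\lambda$ such that for every large $Q$ there is an integer $q$ with
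\[
0<q\le Q,\qquad \max_{2\le j\le\nu}\dist(q\omega_j/\omega_1,\Z)\le Q^{-\lambda}.
\]
\end{definition}

It is well known that $\frac1{\nu-1}\le\hat\lambda(\omega)\le1$. Equality holds on the left whenever $(\omega_j/\omega_1)_{j\ge2}$ is not singular in the sense of Khintchine, and so for almost every $\omega$; see \cite{BL,Ca}.

Let $\partial_\omega$ be the derivative in the direction $\omega$. For $r\ge0$, let $C^r_\omega$ be the Fr\'echet space of real functions $F$ such that $\partial_\omega^mF\in C^r(\T^\nu)$ for all $m\ge0$. Here $C^r$ is the H\"older space when $r\notin\Z$. We denote by $\cF_\omega$ the set of finite-gap sampling functions (see Definition \ref{def: finite gap}). These functions are real analytic, and they include $F=0$.

\begin{theorem}\label{thm: smooth}
Let $\omega$ be a frequency vector and let
\[
0\le r<\frac1{2\hat\lambda(\omega)}.
\]
Then the closure of $\cF_\omega$ in $C^r_\omega$ contains a dense $G_\delta$ set of functions $F$ which satisfy {\rm(1)--(3)} of Theorem \ref{thm: main} for all $d$ and $\theta$.
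\end{theorem}

Since $0\in\cF_\omega$, this implies Theorem \ref{thm: main}, as well as the following.

\begin{corollary}\label{cor: smooth}
The function $F$ in Theorem \ref{thm: main} can be chosen arbitrarily small in $C^r(\T^\nu)$ in each of the following cases:
\begin{itemize}
\item $r<1/2$, for every frequency vector;
\item $r<(\nu-1)/2$, for almost every frequency vector in $\R^\nu$.
\end{itemize}
\end{corollary}

\begin{remark}
Let us comment on the scope of these results.
\begin{itemize}
\item Letting $\nu$ grow, we get counterexamples to the Bethe--Sommerfeld property with Diophantine $\omega$, in every dimension and in every finite smoothness class.
\item For the frequencies \eqref{eq: KS}, the theorem of \cite{KS} does not extend to sampling functions of H\"older class $C^r$ with $r<1/2$, even if the potential is smooth on $\R^2$.
\item We do not know whether the range of $r$ is optimal. For $d\ge2$ our frequencies lie on the coordinate axes, and we make no claim about frequencies in general position, as considered in \cite{KPS}.
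\end{itemize}
\end{remark}

\subsection{Finite-gap potentials with random phases}

When $\omega$ is fixed, approximation by periodic potentials is not available. We use finite-gap potentials whose gap labels lie in $\Z^\nu\cdot\omega$. Given one of them, we open about $1/\delta$ new gaps, with labels about $\delta$ apart, in such a way that all bounded bands become extremely short. The total length of the new gaps is not small, so the trace formula does not show that the potential changes little. We prove that for most choices of the new phases it changes only by about $\delta^{1/2}$ (Theorem \ref{thm: concentration}). The reason is that the Dirichlet eigenvalues have a determinantal law on the isospectral torus. Derivatives are controlled by extending the potential to a complex neighborhood of this torus (Proposition \ref{prop: strip}).

The use of very short bands in a Baire category argument goes back to Avila \cite{Av} and \cite{DFL}. The passage to $\R^d$ through box-counting dimension is taken from \cite{DFG19}. Limits of finite-gap potentials are a classical source of almost periodic operators with absolutely continuous spectrum; see \cite{SY} and the references therein. Many short bands with independent uniform phases also appear in El's model of a soliton gas \cite{El}. Our choice of phases is a nonlinear version of the argument of Salem and Zygmund \cite{SZ} for random trigonometric polynomials.

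\section{Notation and preliminary results}

For a vector $v$, we denote its supremum norm by $|v|$. The upper half-plane is $\C_+$. We write $A\ll B$ if $A\le CB$ for a constant $C$, whose dependence on parameters is specified where needed.

\subsection{Transference}

We use the following form of Khintchine's transference theorem; see \cite[Lemma 3]{BL} or \cite[Ch.~V]{Ca}. There is $C=C(\nu)$ with the following property. Suppose that $\xi\in\R^{\nu-1}$ and that $\max_j\dist(q\xi_j,\Z)\ge C/X$ for all integers $0<q\le Q$. Then for every $t\in\R$ there is $k\in\Z^{\nu-1}$ with $|k|\le X$ and $\dist(k\cdot\xi-t,\Z)\le C/Q$.

\begin{lemma}\label{lem: net}
Let $\lambda>\hat\lambda(\omega)$ and $R>0$. There are arbitrarily small $\delta>0$ such that every $t\in[0,R]$ satisfies $|k\cdot\omega-t|\le\delta$ for some $k\in\Z^\nu$ with $|k|\le\delta^{-\lambda}$.
\end{lemma}

\begin{proof}
Let $\hat\lambda(\omega)<\lambda'<\lambda$ and $\xi=(\omega_j/\omega_1)_{j\ge2}$. The above hypothesis holds with $X=CQ^{\lambda'}$ for arbitrarily large $Q$. Applying the conclusion to $t/\omega_1$, we get $k\in\Z^\nu$ with $|k\cdot\omega-t|\le\delta:=C|\omega_1|/Q$ and $|k|\ll Q^{\lambda'}$. The implied constant depends only on $\omega$ and $R$, so $|k|\le\delta^{-\lambda}$ when $Q$ is large.
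\end{proof}

\subsection{Combs}

A \emph{finite-gap set} is a set of the form
\[
E=[b_0,\infty)\setminus\bigcup_{j=1}^g(a_j,b_j),\qquad b_0<a_1<b_1<\dots<a_g<b_g,
\]
where $g\ge0$. The intervals $(a_j,b_j)$ are its \emph{gaps}, and $I_j=[b_{j-1},a_j]$, $1\le j\le g$, are its \emph{bounded bands}. Put $\Omega=\C\setminus E$.

Given \emph{labels} $0=\kappa_0<\kappa_1<\dots<\kappa_g$ and \emph{heights} $h_1,\dots,h_g>0$, the corresponding \emph{comb} is the slit quadrant
\[
\Pi=\{w:\Re w>0,\ \Im w>0\}\setminus\bigcup_{j=1}^g[\kappa_j,\kappa_j+ih_j].
\]
There is a conformal map $\Theta:\C_+\to\Pi$ with $\Theta(z)\sim\sqrt z/\pi$ at infinity, unique up to a real translation of $z$. It extends continuously to $\R$, and $E=\Theta^{-1}([0,\infty))$ is a finite-gap set. The $j$-th gap is mapped onto the two sides of the $j$-th slit, and $(-\infty,b_0)$ onto the positive imaginary axis. This parametrization of spectra is due to Marchenko and Ostrovskii \cite{MO}.

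We extend $N=\Re\Theta$ and $M=\Im\Theta$ to continuous functions on $\C$ which are invariant under conjugation. Then $M$ is positive and harmonic in $\Omega$, and it vanishes on $E$.

\subsection{Finite-gap potentials}

Let $\cS$ be the compact Riemann surface of
\[
y^2=(b_0-z)\prod_{j=1}^g(a_j-z)(b_j-z).
\]
We denote by $y(z)$ the branch in $\Omega$ which is positive on $(-\infty,b_0)$, and identify $\Omega$ with the corresponding sheet of $\cS$. Let $\eta_1,\dots,\eta_g$ be the holomorphic differentials on $\cS$ with $2\int_{a_j}^{b_j}\eta_i=\delta_{ij}$. They are real on the gaps and imaginary on the bands. Hence
\[
u_i(z)=2\Re\int_{b_0}^z\eta_i
\]
is harmonic in $\Omega$, continuous on the Riemann sphere, and invariant under conjugation. It equals $0$ on $E\cap(-\infty,a_i]$, and $1$ on $E\cap[b_i,\infty)$ and at infinity.

Let $\cD$ be the set of divisors $D=\sum_{j=1}^g(\mu_j,s_jy(\mu_j))$ with $\mu_j\in[a_j,b_j]$ and $s_j=\pm1$. It is a product of $g$ circles. The Abel map with base points $a_1,\dots,a_g$ restricts to the map $\cA:\cD\to\T^g$ given by
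\begin{equation}\label{eq: Abel}
\cA_i(D)=\frac12\sum_{j=1}^gs_j\bigl(u_i(\mu_j)-u_i(a_j)\bigr)\pmod1.
\end{equation}
The next theorem is due to Dubrovin \cite{Du} and Its and Matveev \cite{IM}; see \cite[Ch.~1]{GH}. For the formulation in terms of $u_i$ and $\Theta$, see \cite{SY,JM}.

\begin{theorem}\label{thm: finite gap}
The map $\cA$ is a real analytic diffeomorphism. Define $U:\T^g\to\R$ by
\begin{equation}\label{eq: trace}
U(\cA(D))=b_0+\sum_{j=1}^g(a_j+b_j-2\mu_j),
\end{equation}
and let $\kappa=(\kappa_1,\dots,\kappa_g)$. Then for every $\varphi\in\T^g$, the Schr\"odinger operator on $\R$ with the potential $x\mapsto U(\varphi+x\kappa)$ has purely absolutely continuous spectrum, equal to $E$. Its integrated density of states is $N$.
\end{theorem}

By the Jacobi inversion theorem, the Abel map from effective divisors of degree $g$ to the Jacobian of $\cS$ is onto and birational. Thus \eqref{eq: trace} also defines a meromorphic extension of $U$ to $\C^g$. Note that translating $E$ by a constant adds this constant to $U$.

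\begin{definition}[Finite-gap sampling functions]\label{def: finite gap}
Suppose that $\kappa=K\omega$ for an integer $g\times\nu$ matrix $K$, and let $\varphi_0\in\T^g$. Then
\[
F(\theta)=U(\varphi_0+K\theta),\qquad\theta\in\T^\nu,
\]
is called a \emph{finite-gap sampling function with spectrum $E$}. The set of all such functions, for all combs, is denoted by $\cF_\omega$.
\end{definition}

For such $F$, Theorem \ref{thm: finite gap} applies to $x\mapsto F(\theta+x\omega)$ for every $\theta\in\T^\nu$.

\section{Estimates on the isospectral torus}

The results of this section hold for any finite-gap set with $g\ge1$. It is important that their constants do not depend on $g$.

\subsection{Decay of harmonic measure}

\begin{lemma}\label{lem: decay}
Let $z\in\Omega$ with $\Im z\ge0$. Let $\iota=0$ if $\Theta(z)$ lies to the left of the $i$-th slit or on its left side, and $\iota=1$ if it lies to the right of it or on its right side.
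\begin{enumerate}
\item If $M(z)<h_i$, then $|u_i(z)-\iota|\le M(z)/h_i$.
\item If $N(z)\ne\kappa_i$, then $|u_i(z)-\iota|\le6\bigl(M(z)/|N(z)-\kappa_i|\bigr)^{1/2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $u=|u_i-\iota|$. The $i$-th slit divides $\Omega\cap\{M<h_i\}$ into a left part and a right part. On the boundary of the part containing $z$, either $u=0$ or $M=h_i$. The left part is bounded, and for $\iota=1$ the function $u$ vanishes at infinity. So (1) follows from the maximum principle.

For (2), let $J$ be the open interval between $N(z)$ and $\kappa_i$, and let $L$ be its length. Fix $\rho>0$ and put
\[
v=\max(u-M/\rho,0),\qquad p=v(z).
\]
We claim that $p\le9\rho/L$. We may assume $p>0$. Let $0<p'<p$, and let $O$ be the component of $\{v>p'\}$ in $\C$ which contains $z$. If $O$ did not meet $\{N=\kappa_i\}$, it would be a bounded subset of $\Omega$, contradicting the maximum principle for $u-M/\rho$. Hence $N(O)\supset J$.

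We transfer $v$ to $\Pi$. By symmetry, for every $x\in J$ which is not a label, the half-line $\Re w=x$ contains a point where $v>p'$. On this half-line, $v$ vanishes for $\Im w=0$ and for $\Im w\ge\rho$. Letting $p'\to p$, we see that the integral of $|\nabla v|^2$ over it is at least $p^2/\rho$.

Let $\chi$ be the piecewise linear function of $N$ which equals $1$ on the middle third of $J$ and $0$ outside $J$. The function $\chi^2v$ has compact support and finite Dirichlet integral, and it vanishes on $E$. Since $u-M/\rho$ is harmonic in $\Omega$, we have $\int\nabla v\cdot\nabla(\chi^2v)=0$. The Cauchy--Schwarz inequality gives $\int\chi^2|\nabla v|^2\le4\int v^2|\nabla\chi|^2$. By symmetry and conformal invariance we may compute both sides in $\Pi$, and we get
\[
\frac L3\cdot\frac{p^2}\rho\le4\cdot\frac{2L\rho}3\cdot\frac9{L^2}.
\]
This proves the claim. Thus $u(z)\le M(z)/\rho+9\rho/L$, and we take $\rho=\frac13\sqrt{M(z)L}$.
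\end{proof}

\subsection{The law of the divisor}

We equip $\cD$ with the pull-back of the Haar probability measure under $\cA$, and denote expectation by $\EE$.

\begin{lemma}\label{lem: determinant}
The signs $s_j$ are independent, uniformly distributed, and independent of $(\mu_1,\dots,\mu_g)$. For bounded measurable functions $f_1,\dots,f_g$ we have
\begin{equation}\label{eq: determinant}
\EE\prod_{j=1}^gf_j(\mu_j)=\det\left(\int_{a_j}^{b_j}f_j(\mu)\,u_i'(\mu)\,d\mu\right)_{i,j=1}^g.
\end{equation}
\end{lemma}

\begin{proof}
For each choice of the signs, the Jacobian of \eqref{eq: Abel} on the product of the gaps has absolute value $2^{-g}|\det(u_i'(\mu_j))|$. It does not depend on the signs, which proves the first assertion. The determinant does not vanish, since $\cA$ is a diffeomorphism, so its sign is constant. Its $j$-th column depends only on $\mu_j$, and so we can integrate column by column. This gives \eqref{eq: determinant} up to a sign. Taking all $f_j=1$ shows that the sign is $+$.
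\end{proof}

\subsection{Holomorphic extension}\label{sec: extension}

For $t\in\R^g$, consider the bounded harmonic function in $\Omega$ which equals $t_j$ on $I_j$ and $0$ on $[b_g,\infty)$. It is a linear combination of the functions $1-u_i$. In $\C_+$ it is the real part of a bounded holomorphic function $\Psi_t$, which we normalize by $\Im\Psi_t=0$ on $(-\infty,b_0)$. On the $j$-th gap, $\Im\Psi_t$ is equal to a constant $\tau_j(t)$.

The function $\Im\Psi_t$ extends harmonically across the bands by even reflection. So the maximum principle gives
\begin{equation}\label{eq: max principle}
|\Im\Psi_t|\le|\tau(t)|\quad\text{on }\C_+.
\end{equation}
In particular, the linear map $t\mapsto\tau(t)$ is invertible. Let $\Gamma=\Gamma(E)$ be the least constant such that $|t|\le\Gamma|\tau(t)|$ for all $t\in\R^g$.

The proof of the next result uses a positivity argument of the kind found in the Helson--Szeg\H o theorem \cite{HS}.

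\begin{proposition}\label{prop: strip}
The function $U$ is holomorphic in $\{\varphi\in\C^g:|\Im\varphi|<1/(6\Gamma)\}$, and satisfies $|U-b_0|\le61(b_g-b_0)$ there.
\end{proposition}

\begin{proof}
Put $\ell=b_g-b_0$. Since $U$ is meromorphic, it suffices to prove the bound at almost every point $\varphi+i\tau$ of this domain, where $\varphi,\tau\in\R^g$. Let $D=\cA^{-1}(\varphi)$. Let $D^*$ be an effective divisor of degree $g$ with Abel image $\varphi+i\tau$, and let $\mu_j^*\in\C$ be the projections of its points. After discarding a null set, we may assume that neither divisor has a point over $E\cup\{\infty\}$. Since $|U(\varphi)-b_0|\le\ell$, it is enough to show that
\begin{equation}\label{eq: goal}
\Bigl|\sum_{j}\mu_j-\sum_j\mu_j^*\Bigr|\le30\ell.
\end{equation}

\textbf{A function with small jumps.}
Let $\beta_j$ be the cycle in $\cS$ which lies over $I_j$, oriented from left to right on the upper rim of $I_j$ in $\Omega$. Let $v_i$ be a harmonic conjugate of $u_i$ in $\C_+$. For $t\in\R^g$, Green's identity for $\Re\Psi_t$ and $u_i-1$ gives
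\[
\sum_jt_j\oint_{\beta_j}\eta_i=\sqrt{-1}\int_E\Re\Psi_t\,dv_i=\sqrt{-1}\int_E(u_i-1)\,d\Im\Psi_t=-\sqrt{-1}\,\tau_i(t).
\]
Choose $t$ with $\tau(t)=-\tau$, so that $|t|\le1/6$. Then there is a $1$-chain $\sigma$ with boundary $D^*-D$ such that $\int_\sigma\eta=\sum_jt_j\oint_{\beta_j}\eta$ for all holomorphic differentials $\eta$.

The cycles $\beta_j$ form one half of a canonical homology basis. We apply the reciprocity law for differentials of the first and third kinds, as in the proof of Abel's theorem \cite[Ch.~III]{FK}. It gives a differential with simple poles and residue divisor $D^*-D$, whose periods modulo $2\pi i\Z$ are $0$ on $\beta_j$ and $2\pi it_j$ on the dual cycle. Let $f$ be the exponential of its integral from $\infty$. Then $f$ is a single-valued meromorphic function on $\cS\setminus\bigcup_j\beta_j$, with divisor $D^*-D$ and $f(\infty)=1$. Its boundary values on the two sides of $\beta_j$ differ by the factor $e^{\pm2\pi it_j}$.

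For $z\in\Omega$ put $f_\pm(z)=f(z,\pm y(z))$ and $B(z)=\overline{f_-(\bar z)}$. The upper rim of a band on one sheet is glued to its lower rim on the other sheet. Hence, on both rims of $E$,
\begin{equation}\label{eq: jump}
f_+=\gamma\overline B,
\end{equation}
where $\gamma=e^{\pm2\pi it_j}$ on $I_j$ and $\gamma=1$ on $[b_g,\infty)$. Note that $\Re\gamma\ge1/2$ and $|\gamma-1|\le1$.

\textbf{An $L^2$ bound.}
Let $P(z)=\prod_j(\mu_j-z)$ and $G=P/(2y)$. The boundary values of $G$ on the upper and lower rims of $E$ are $i|G|$ and $-i|G|$, and
\[
G(z)=\frac1\pi\int_E\frac{|G(x)|}{x-z}\,dx.
\]
Let $m$ be the measure $|G(x)|\,dx$ on the union of the two rims of $E$. Let $E_0$ be the part of this union over the bounded bands. At $z=b_0-\ell$ we have
\[
\frac{m(E_0)}{4\pi\ell}\le G(z)\le\frac1{2\sqrt\ell}\prod_j\Bigl(\frac{b_j-z}{a_j-z}\Bigr)^{1/2}\le\frac{\sqrt2}{2\sqrt\ell},
\]
and so $m(E_0)\le3\pi\sqrt\ell$.

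At each $\mu_j$, at most one of $f_+$ and $B$ has a pole, and this pole is simple. Thus $(f_+-1)(B-1)G$ is holomorphic in $\Omega$. It is $O(|z|^{-3/2})$ at infinity, so by Cauchy's theorem and \eqref{eq: jump},
\[
\int\gamma\,|B-1|^2\,dm=-\int_{E_0}(\gamma-1)(B-1)\,dm.
\]
Taking real parts gives $\norm{B-1}_{L^2(m)}\le2m(E_0)^{1/2}$. Therefore
\begin{equation}\label{eq: L2}
\int_{E_0}|B|^2\,dm\le9m(E_0).
\end{equation}

\textbf{Conclusion.}
The product $f_+f_-$ has no jump across $E$, so it is the rational function $P^*/P$, where $P^*(z)=\prod_j(\mu_j^*-z)$. For $x\in E$ its absolute value is $|B(x+i0)B(x-i0)|$. By \eqref{eq: L2}, we get $\int_{E_0}|P^*/P-1|\,dm\le10m(E_0)$. The function
\[
(P^*/P-1)\,G(z)\sqrt{b_g-z}
\]
is holomorphic outside the bounded bands, and at infinity it equals $\frac1{2z}\sum_j(\mu_j-\mu_j^*)+O(|z|^{-2})$. Integrating it around the bounded bands, we obtain
\[
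\pi\Bigl|\sum_j(\mu_j-\mu_j^*)\Bigr|\le10\sqrt\ell\,m(E_0)\le30\pi\ell.
\]
This is \eqref{eq: goal}.
\end{proof}

\section{Refinements of a comb}\label{sec: refinements}

In this section and the next we fix a comb $\Pi$, together with $\Theta$ and $E$. We also fix $R\ge\kappa_g+1$ and $0<\eps<1/10$. All implied constants, and the positive constants $c,C$, may depend on these data. They do not depend on the parameter $\delta>0$, which is assumed to be small enough, or on the choice of the refinement below. Put
\[
h=\delta^{1-\eps}.
\]

\begin{definition}[Refinements]
A \emph{$\delta$-refinement} of $\Pi$ is a comb $\wt\Pi$ obtained by adding slits of height $h$ to $\Pi$, such that its labels $0=\wt\kappa_0<\wt\kappa_1<\dots<\wt\kappa_n$ satisfy
\[
\delta\le\wt\kappa_j-\wt\kappa_{j-1}\le6\delta\quad(1\le j\le n),\qquad R\le\wt\kappa_n\le R+1.
\]
\end{definition}

Objects attached to $\wt\Pi$ carry a tilde. Note that $n\ll1/\delta$. We call a slit, a gap or an index \emph{old} if it comes from $\Pi$, and \emph{new} otherwise. We use an old index also for the corresponding gap of $E$.

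The map $\Phi=\Theta^{-1}\circ\wt\Theta$ sends $\C_+$ conformally onto $\C_+$ with finitely many arcs removed, one for each new slit. It is real on $\R$ outside the new gaps. It maps $\wt b_0$ to $b_0$, and each old gap onto the corresponding gap of $E$. By reflection, $\Phi(z)=z+\mathrm{const}+O(1/z)$ at infinity. We fix the translation in the choice of $\wt\Theta$ so that the constant is zero.

\begin{lemma}\label{lem: geometry}
For any $\delta$-refinement we have the following.
\begin{enumerate}
\item $|\Phi(z)-z|\ll\delta^{1-2\eps}$ for $\Im z\ge0$.
\item Every new gap has length $\ll\delta^{1-2\eps}$.
\item Every bounded band of $\wt E$ has length $\ll\exp(-\delta^{-\eps}/2)$.
\item $\Gamma(\wt E)\ll\delta^{-\eps}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The old labels divide $[0,R+1]$ into intervals. Consider a rectangle of small fixed height over one of them. By Schwarz reflection in the boundary of $\Pi$, the map $\Theta^{-1}$ is Lipschitz on this rectangle. Hence each of the removed arcs has diameter $\ll h$, and $0\le\Im\Phi\ll h$ on $\R$. If we replace $\Phi$ on each new gap by its common value at the two endpoints, we get a nondecreasing function on $\R$. It follows that $f(x)=\Re\Phi(x)-x$ satisfies
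\begin{equation}\label{eq: monotone}
f(x')\ge f(x)-(x'-x)-Ch\qquad\text{for }x<x'.
\end{equation}

Let $L$ be the length of the convex hull of the new gaps. Up to sign, $f$ is the Hilbert transform of $\Im\Phi$. So $\norm f_{L^p}\le C_phL^{1/p}$ for $1<p<\infty$. Since $\Re\Phi$ is bounded on this convex hull, $\norm f_{L^2}^2\gg L^3$ if $L$ is large. Hence $L\ll1$.

Suppose that $|f(x)|=A\ge4Ch$. By \eqref{eq: monotone}, $|f|\ge A/2$ on an interval of length $A/4$ with endpoint $x$. Thus $A^{1+1/p}\ll h$, and for a large fixed $p$ this gives $A\ll\delta^{1-2\eps}$. This proves (1) on $\R$, and so on $\C_+$ by the maximum principle. Part (2) follows, since $\Phi$ takes the same value at the two endpoints of a new gap.

For (3), let $l=\wt\kappa_j-\wt\kappa_{j-1}$, and consider the rectangle of height $h$ over $(\wt\kappa_{j-1},\wt\kappa_j)$. The function $\wt\Theta^{-1}$ is real on its base and on its vertical sides, and it is $O(1)$ on the rectangle by (1). The variable $\zeta=\cos(\pi(w-\wt\kappa_{j-1})/l)$ maps the rectangle onto half of an ellipse, and these three sides onto the major axis. By reflection, $\wt\Theta^{-1}$ becomes a bounded holomorphic function of $\zeta$ in the disc $|\zeta|<\sinh(\pi h/l)$. The $j$-th band is the image of $[-1,1]$. Since $\pi h/l\ge\delta^{-\eps}/2$, Cauchy's estimate gives (3).

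For (4), let $t\in\R^n$, and transfer the function $\Psi_t$ of \S\ref{sec: extension} to $\wt\Pi$. Its imaginary part extends by reflection to the right half-plane with the slits and their mirror images removed. Let $\rho(w)$ be the distance from $w$ to the boundary of this domain. By \eqref{eq: max principle} and the gradient estimate for harmonic functions,
\[
|\Psi_t'(w)|\le2|\tau(t)|/\rho(w).
\]
At the midpoint $x$ of $(\wt\kappa_{j-1},\wt\kappa_j)$ we have $\Re\Psi_t=t_j$, while $\Re\Psi_t(R+2)=0$. So it is enough to join $x$ to $R+2$ by a path with $\int|dw|/\rho\ll\delta^{-\eps}$.

First, we go vertically from $x$ to $x+2ih$. Here $\rho\ge\delta/2$, so the contribution is at most $4\delta^{-\eps}$. Next, let $J$ be the component containing $x$ of $(0,\infty)$ with the old labels removed. Fix a point $w_J$ with $\Re w_J\in J$ and $\Im w_J=1$. The convex set $\{\Re w\in J,\ \Im w>h\}$ lies in $\wt\Pi$. Hence on the segment from $x+2ih$ to $w_J$, parametrized by $0\le s\le1$, we have $\rho\gg\delta+s$. Its contribution is $\ll\log(1/\delta)$. Finally, we join $w_J$ to $R+2$ by a fixed path in $\Pi$, which contributes $O(1)$.
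\end{proof}

We also need to compare the harmonic measures of the two sets.

\begin{lemma}\label{lem: comparison}
For every old index $i$ we have $|\wt u_i-u_i\circ\Phi|\le2h/h_i$ on the closed upper half-plane.
\end{lemma}

\begin{proof}
Note that $M\circ\Phi=\wt M$. Where $\wt M\le h$, both functions are within $h/h_i$ of the same constant, by Lemma \ref{lem: decay}(1). The open set $\{\wt M>h\}$ does not meet the new gaps, so $\Phi$ extends by reflection to a holomorphic map from this set into $\Omega$. There $\wt u_i-u_i\circ\Phi$ is harmonic and tends to zero at infinity. The claim follows from the maximum principle.
\end{proof}

\section{Concentration for random phases}

We keep the notation of \S\ref{sec: refinements}. We write the points of $\T^n$ as $(\varphi,\psi)$, where $\varphi\in\T^g$ consists of the old coordinates and $\psi\in\T^{n-g}$ of the new ones. The following is our main estimate.

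\begin{theorem}\label{thm: concentration}
For any $\delta$-refinement there is a real number $c_0=O(1)$ such that the function
\[
W(\varphi,\psi)=\wt U(\varphi,\psi)-c_0-U(\varphi)
\]
satisfies $|W|\ll\delta^{1/2-4\eps}$ outside a subset of $\T^n$ of Haar measure $\ll\exp(-\delta^{-\eps})$.
\end{theorem}

\begin{proof}
Let $(\varphi,\psi)$ be Haar distributed, and let $\wt D$ be the corresponding divisor, with coordinates $(\mu_j,s_j)$. Let $D\in\cD$ be the divisor with coordinates $(\Phi(\mu_j),s_j)$, where $j$ runs over the old indices. Put
\[
S=\sum_{j\text{ new}}(\wt a_j+\wt b_j-2\mu_j),\qquad c_0=\EE S.
\]
Then $|S|\le\wt b_n-\wt b_0\ll1$. By \eqref{eq: trace} and Lemma \ref{lem: geometry}(1),
\[
W=U(\cA(D))-U(\varphi)+(S-\EE S)+O(\delta^{1-2\eps}).
\]
Since $U$ is Lipschitz, it suffices to bound $\cA(D)-\varphi$ and $S-\EE S$.

\textbf{The old gaps.}
Let $i$ be an old index. By \eqref{eq: Abel} and Lemma \ref{lem: comparison},
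\[
\varphi_i-\cA_i(D)=\frac12\sum_{j\text{ new}}s_j\bigl(\wt u_i(\mu_j)-\wt u_i(\wt a_j)\bigr)+O(h)\pmod1.
\]
By Lemma \ref{lem: decay}(1), each term of the sum is $O(h)$. So the sum of the squares of the terms is $\ll h^2/\delta=\delta^{1-2\eps}$. Given all the $\mu_j$, the signs are independent and uniform, by Lemma \ref{lem: determinant}. By Hoeffding's inequality, the sum exceeds $\delta^{1/2-4\eps}$ in absolute value with probability at most $2\exp(-c\delta^{-6\eps})$. There are only $g$ old indices, so this gives the required bound for $\cA(D)-\varphi$.

\textbf{The new gaps.}
Let $l$ be the maximal length of a new gap, so that $l\ll\delta^{1-2\eps}$. Let $t=\pm\delta^{-1/2+3\eps}$, and note that $|t|l\le1/2$. For new $j$ put
\[
f_j(\mu)=\exp\bigl(-2t(\mu-\EE\mu_j)\bigr),
\]
and for old $j$ put $f_j=1$. By Lemma \ref{lem: determinant},
\[
\EE e^{t(S-\EE S)}=\det T,\qquad T_{ij}=\int_{\wt a_j}^{\wt b_j}f_j(\mu)\,\wt u_i'(\mu)\,d\mu.
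\]
The old columns of $T$ are columns of the identity matrix. Let $j$ be new. Applying \eqref{eq: determinant} with only one nonconstant factor, we get
\[
T_{jj}=\EE f_j(\mu_j)=1+O(t^2l^2),
\]
since the exponent in $f_j(\mu_j)$ has mean zero. For $i\ne j$, the function $\wt u_i-\wt u_i(\wt a_j)$ vanishes at both ends of the $j$-th gap. On this gap, $\wt M\le h$ and $|\wt N-\wt\kappa_i|\ge\delta|i-j|$. Integrating by parts and using Lemma \ref{lem: decay}(2), we obtain
\[
|T_{ij}|=\left|\int_{\wt a_j}^{\wt b_j}f_j'(\mu)\bigl(\wt u_i(\mu)-\wt u_i(\wt a_j)\bigr)\,d\mu\right|\ll|t|\,l\left(\frac{\delta^{-\eps}}{|i-j|}\right)^{1/2}.
\]
Since $t^2l^2\ll\delta^{1+2\eps}$, it follows that
\[
\sum_iT_{ij}^2\le1+C\delta^{1+\eps}\log(1/\delta)\le1+\delta.
\]
There are $n\ll1/\delta$ columns, so Hadamard's inequality gives $\det T\ll1$. By Markov's inequality, applied for both signs of $t$, the probability that $|S-\EE S|>\delta^{1/2-4\eps}$ is $\ll\exp(-\delta^{-\eps})$.
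\end{proof}

The exceptional set is so small that, at the cost of a constant factor, the estimate holds everywhere on a suitable translate of a subtorus.

\begin{corollary}\label{cor: subtorus}
The function $W$ is holomorphic and $O(1)$ for $|\Im(\varphi,\psi)|<c\delta^\eps$. Moreover, let $K'$ be an integer $(n-g)\times\nu$ matrix whose entries have absolute value at most $\delta^{-2}$. Then there is $\psi_0\in\T^{n-g}$ such that
\[
|W(\varphi,\psi_0+K'\theta)|\ll\delta^{1/2-4\eps}\qquad\text{for all }\varphi\in\T^g,\ \theta\in\T^\nu.
\]
Here the constants may also depend on $\nu$.
\end{corollary}

\begin{proof}
The first assertion follows from Proposition \ref{prop: strip} and Lemma \ref{lem: geometry}, since $U$ is a fixed real analytic function. By Cauchy's estimate, the function $(\varphi,\theta)\mapsto W(\varphi,\psi+K'\theta)$ then has Lipschitz constant $\ll\delta^{-3}$, for every $\psi$.

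For every $\theta$, the map $(\varphi,\psi)\mapsto(\varphi,\psi+K'\theta)$ preserves the Haar measure. By Fubini's theorem, there is $\psi_0$ such that the bound of Theorem \ref{thm: concentration} holds at $(\varphi,\psi_0+K'\theta)$ for all $(\varphi,\theta)$ outside a subset of $\T^{g+\nu}$ of measure $\ll\exp(-\delta^{-\eps})$. Since $g+\nu$ is fixed, this subset contains no cube of side $\delta^4$. The Lipschitz bound completes the proof.
\end{proof}

\section{Existence of sampling functions with thin spectrum}

For a sampling function $F$, let $\Sigma(F)$ be the spectrum of the operator on $\R$ with the potential $x\mapsto F(\theta+x\omega)$. It does not depend on $\theta$, since the linear flow with frequency $\omega$ is minimal. We first show that the bands of a finite-gap sampling function can be made very short by a small perturbation.

\begin{proposition}\label{prop: step}
Let $0\le r<1/(2\hat\lambda(\omega))$, $F\in\cF_\omega$ and $m\in\N$. Every neighborhood of $F$ in $C^r_\omega$ contains a function $\wt F\in\cF_\omega$ with the following property.
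\begin{itemize}
\item[$(*)_m$] For some $0<\rho<1/m$, the set $\Sigma(\wt F)\cap(-\infty,m]$ is covered by fewer than $\rho^{-1/m}$ open intervals of length $\rho$.
\end{itemize}
\end{proposition}

\begin{proof}
Write $F(\theta)=U(\varphi_0+K\theta)$, and let $\Pi$ be the corresponding comb. We may assume that the neighborhood is defined by the seminorms $\norm{\partial_\omega^p\,\cdot\,}_{C^r}$ with $0\le p\le p_0$. Choose $\hat\lambda(\omega)<\lambda<2$ and $0<\eps<1/10$ such that
\begin{equation}\label{eq: exponents}
\tfrac12-5\eps-p_0\eps-r(\lambda+\eps)>0.
\end{equation}
Choose $R\ge\kappa_g+1$ with $\pi^2R^2>m+\norm F_\infty+1$.

\textbf{The new labels.}
Let $\delta$ be small and as in Lemma \ref{lem: net}, applied with $R+1$. For each integer $1\le q\le R/(3\delta)+2$, choose $k_q\in\Z^\nu$ with
\[
|k_q|\le\delta^{-\lambda},\qquad|k_q\cdot\omega-3q\delta|\le\delta.
\]
Consecutive numbers $k_q\cdot\omega$ differ by at least $\delta$ and at most $5\delta$. We discard those at distance less than $\delta$ from an old label, and add slits of height $h$ at the others. The result is a $\delta$-refinement of $\Pi$. Let $K'$ be the matrix whose rows are the remaining $k_q$, let $\psi_0$ be given by Corollary \ref{cor: subtorus}, and define
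\[
\wt F(\theta)=\wt U(\varphi_0+K\theta,\psi_0+K'\theta)-c_0.
\]
Then $\wt F\in\cF_\omega$ and $\Sigma(\wt F)=\wt E-c_0$.

\textbf{The size of the perturbation.}
Let $\wt K$ be the matrix formed by the rows of $K$ and $K'$, and put
\[
Z(\theta)=\wt F(\theta)-F(\theta)=W(\varphi_0+K\theta,\psi_0+K'\theta).
\]
Let $\theta,\xi\in\R^\nu$ with $|\wt K\xi|<c\delta^\eps$. By Corollary \ref{cor: subtorus}, the function $s\mapsto Z(\theta+s\xi)$ is holomorphic and $O(1)$ for $|\Im s|\le1$, and it is $O(\delta^{1/2-4\eps})$ for real $s$. We apply the three lines theorem at $s=i\eps$, and conclude that
\[
|Z(\theta)|\ll\delta^{1/2-5\eps}\qquad\text{for all }\theta\in\C^\nu\text{ with }|\wt K\Im\theta|<c\eps\delta^\eps.
\]
The entries of $\wt K$ are at most $\delta^{-\lambda}$ in absolute value, and $|\wt K\omega|\le R+1$. Hence, for a small constant $c'$, this bound holds at all points $\theta+\zeta+s\omega$ with $\theta\in\R^\nu$, $\zeta\in\C^\nu$, $s\in\C$, $|\zeta|\le c'\delta^{\lambda+\eps}$ and $|s|\le c'\delta^\eps$. Cauchy's estimates give
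\[
\norm{\partial_\omega^pZ}_{C^r}\ll\delta^{1/2-5\eps-p\eps-r(\lambda+\eps)},\qquad0\le p\le p_0,
\]
where for $r\notin\Z$ we interpolate between the two adjacent integers. By \eqref{eq: exponents}, if $\delta$ is small, then $\wt F$ lies in the given neighborhood and $\norm Z_\infty\le1$.

\textbf{The spectrum.}
Let $[b,\infty)$ be the unbounded band of $\Sigma(\wt F)$. The integrated density of states at $b$ equals $\wt\kappa_n\ge R$. By comparison with the constant potential $-\|\wt F\|_\infty$, it is at most $\pi^{-1}(b+\|\wt F\|_\infty)^{1/2}$. So $b>m$, by the choice of $R$.

Therefore $\Sigma(\wt F)\cap(-\infty,m]$ lies in the union of the $n\ll1/\delta$ bounded bands. By Lemma \ref{lem: geometry}(3), each of them is shorter than $\rho=\delta^{2m}$ when $\delta$ is small. Since $n<\delta^{-2}=\rho^{-1/m}$, this proves $(*)_m$.
\end{proof}

\subsection{Proof of Theorem \ref{thm: smooth}}

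Let $X$ be the closure of $\cF_\omega$ in $C^r_\omega$. It is a complete metric space. Let $\mathcal O_m$ be the set of functions in $X$ which satisfy $(*)_m$. It is dense by Proposition \ref{prop: step}. It is also open, since $\Sigma(F)$ is closed and bounded below, and the Hausdorff distance between $\Sigma(F_1)$ and $\Sigma(F_2)$ is at most $\norm{F_1-F_2}_\infty$.

To exclude eigenvalues we use Simon's category argument \cite{Si}, uniformly in the phase. Let $(\phi_k)$ be an orthonormal basis of $L^2(\R)$. For $F\in X$ and $\theta\in\T^\nu$, let $\sigma_{F,\theta,k}$ be the spectral measure of $\phi_k$ for the operator on $\R$ with the potential $x\mapsto F(\theta+x\omega)$. For $e\in\R$ we have
\[
\sigma_{F,\theta,k}(\{e\})=\inf_{s>0}\int\frac{s^2}{(x-e)^2+s^2}\,d\sigma_{F,\theta,k}(x).
\]
By the resolvent identity, each of these integrals is continuous in $(F,\theta,e)$. So the left hand side is upper semicontinuous. Since $\T^\nu\times[-m,m]$ is compact, the set
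\[
\mathcal C_m=\bigl\{F\in X:\ \sigma_{F,\theta,k}(\{e\})<1/m\ \text{ for all }\theta\in\T^\nu,\ |e|\le m,\ k\le m\bigr\}
\]
is open. It contains $\cF_\omega$ by Theorem \ref{thm: finite gap}, and so it is dense.

By Baire's theorem, $\bigcap_m(\mathcal O_m\cap\mathcal C_m)$ is a dense $G_\delta$ subset of $X$. Let $F$ belong to it, let $d\ge1$ and $\theta\in(\T^\nu)^d$, and put $V=V_{F,\theta}$. We verify the three properties in Theorem \ref{thm: main}.

Property (1) holds because all the functions $\partial_\omega^pF$ are continuous.

By separation of variables, the spectrum of $H_V$ is the sum of $d$ copies of $\Sigma(F)$. This sum is closed, since $\Sigma(F)$ is closed and bounded below. Let $\Sigma'$ be a bounded subset of it. For all large $m$, the set $\Sigma'$ lies in the sum of $d$ copies of $\Sigma(F)\cap(-\infty,m]$. By $(*)_m$, it is covered by fewer than $\rho_m^{-d/m}$ intervals of length $d\rho_m$, for some $\rho_m<1/m$. Letting $m\to\infty$, we see that $\Sigma'$ has lower box-counting dimension zero. This proves (2).

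Finally, since $F\in\bigcap_m\mathcal C_m$, none of the $d$ one-dimensional operators has an eigenvalue. The spectral measure of a product vector $\phi_{k_1}\otimes\dots\otimes\phi_{k_d}$ for $H_V$ is a convolution of continuous measures, and so it is continuous. These vectors form a basis of $L^2(\R^d)$, hence $H_V$ has no eigenvalues. By (2), it has no absolutely continuous spectrum either. This proves (3). \qed

\end{document}
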